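# Asymptotic completeness for periodically driven $N$-body systems in the plane and in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness for any number of quantum particles in $\mathbb R^d$, $d\ge2$, with smooth time-periodic short-range pair potentials of arbitrary size. Nothing is assumed about thresholds, resonances or the spectra of subsystems. The critical case is the plane, where free dispersion is not integrable in time. We represent solutions by measures on approximate classical paths and show that each path has only polylogarithmically many linear pieces. Together with an average over rotations, this shows that fragments emitted by a cluster miss all other particles. For arbitrary time dependence, the same argument gives asymptotic clustering.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Classical paths. 4. Outgoing waves. 5. Arbitrary time dependence. 6. Periodic time dependence. 7. Discussion.

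## 1 Introduction

This paper concerns the large-time behaviour of $N$ quantum particles in $\mathbb R^d$ with Hamiltonian
$$H(t)=-\sum_i\frac{\Delta_i}{2m_i}+\sum_{i<k}V_{ik}(t,x_i-x_k).$$
The potentials are smooth and of short range, as made precise in Section 2. The main example is a system of charges in an alternating electric field, which has this form in an oscillating frame. For periodic $H(t)$, asymptotic completeness says that every solution is eventually a superposition of freely moving clusters, each in a Floquet bound state.

For time-independent potentials this is the theorem of Sigal and Soffer [14], with later proofs and extensions by Graf [7] and Dereziński [5]. For two periodically driven particles it is due to Yajima [18] and Howland [8]. Korotyaev [10] and Nakamura [12] treated three particles under additional hypotheses, and Yajima [19] treated small potentials. Møller and Skibsted [11] developed the spectral theory for all $N$; see also Adachi [1]. Skibsted points to the general scattering problem in [15] and studies it in [16] through a subspace of states of finite asymptotic energy. To our knowledge, completeness is open in the literature for every $N\ge3$. The obstacle is that energy is not conserved. A particle might be emitted by one cluster, absorbed by another and emitted again, at ever higher speed.

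Our first main result, Theorem 12, holds for $d\ge2$ and arbitrary time dependence. It says that a state either breaks into independent subsystems or spreads more slowly than $t^{1-\varepsilon_0}$. The second, Theorem 16, is asymptotic completeness for periodic potentials, for all $N$ and all $d\ge2$.

The starting point is an idea of van Nuland and van de Ven [13, Section 3.2], who used it to show that oscillator dynamics preserves the commutative resolvent algebra. Two particles with large relative phase space coordinates spend little time near each other, so their interaction can be dropped. When no interaction can be dropped, the relative variables are confined and the rest of the motion is linear. An induction combines the two cases and shows that the flow is asymptotically linear. We need this over long times. Lemma 2 is the same dichotomy, and Proposition 4 is a quantitative form of asymptotic linearity.

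The plane needs the full strength of Proposition 4. For $d\ge3$ the free decay $t^{-d/2}$ is integrable, a fact used in many-body scattering since Iorio and O'Carroll [9]. For $d=2$ it is not. There is also a geometric obstruction. An emitted wave may be concentrated near an expanding circle, and a target receiving many small kicks, of bounded total size, could follow that circle and intercept the whole wave. Bounds of virial type control only the total size of the kicks. We bound their number.

Several other ideas are borrowed. The paths are a phase space version of Bohmian trajectories. The convex function in Section 3.2 combines the interaction Morawetz weight [4] with Graf's maximum over partitions [7]. Proposition 4 is an analogue of the collision bounds for hard balls [3]. Subpolynomial momentum bounds go back to Bourgain [2], and the cutoffs $Q_\tau$ resemble those of Soffer and Wu, reviewed in [17]. Lemma 17 is a Mourre estimate of the kind established in [11], which we prove by the induction of Froese and Herbst [6].

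Section 2 sets up the model and constructs the paths, and Section 3 studies them by classical arguments. Section 4 shows that outgoing waves miss all targets. The two theorems are proved in Sections 5 and 6, and Section 7 describes what remains open.

## 2 Preliminaries

### 2.1 Configuration space and clusters

Let $X=\{x\in(\mathbb R^d)^N:\sum m_ix_i=0\}$, with metric $\sum m_i|x_i|^2$ and $m_i>0$. The components of $p=-i\nabla$ in this metric are the particle velocities. Points of phase space are written $(x,v)\in X\times X$. For a set $G$ of particles, $M_G$ is its mass, and $x_G,v_G$ are the position and velocity of its centre of mass.

For a partition $a$ of the particles into clusters, let $x_a$ be obtained by moving each particle to the centre of mass of its cluster. Put $x^a=x-x_a$. This gives an orthogonal decomposition $X=X^a\oplus X_a$. We write $b<a$ if $b$ strictly refines $a$. A partition is *proper* if it has at least two clusters.

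### 2.2 The Hamiltonian

We take $H(t)=\frac12p^2+V(t,x)$ on $\mathcal H=L^2(X)$, where $V=\sum_{i<k}V_{ik}(t,x_i-x_k)$.

**Assumption 1.** *We have $d\ge2$. Each $V_{ik}$ is real, continuous, and smooth in its second variable. For some $\mu>1$ and every $\alpha$,*
$$|\partial_y^\alpha V_{ik}(t,y)|\le C_\alpha\langle y\rangle^{-\mu-|\alpha|}\qquad(t\in\mathbb R,\ y\in\mathbb R^d).$$

Let $I_a$ be the sum of the potentials between different clusters of $a$, and put $H_a=H-I_a=\frac12p_a^2+H^a$. The propagators are $U$, $U_a$ and $U^a$. They preserve Sobolev spaces, with polynomial bounds in time. The cluster wave operators are
$$W_a=\operatorname*{s-lim}_{t\to\infty}U(0,t)U_a(t,0).$$
Their existence is proved in Corollary 11.

### 2.3 Localization in phase space

Throughout, $T$ is a large parameter and $c,C$ are positive constants independent of it. A quantity is *negligible* if it is $O(T^{-n})$ for all $n$. Norms and time intervals are bounded by fixed powers of $T$, so negligible errors can be summed and integrated. We often omit them from inequalities. A vector $u$ *has momenta at most $K$* if $\|1(|p|>K)u\|$ is negligible.

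We use two kinds of *resolution* $(r,\delta)$:

- *coarse*: $r=1$ and $T^c\le\delta\le T^C$;
- *fine*: $r=\delta^{-2}$ and $T^{-C}\le\delta\le T^{-c}$.

Put $h=(r\delta)^{1/4}$. Let $\mathcal W:L^2(X)\to L^2(X\times X)$ be the isometric wave packet transform with an isotropic Gaussian window of width $r/h^2$. Its momentum width is $\delta/h^2$. A *cell* is the set $\{|x|\le r,\ |v|\le\delta\}$, and $A^+$ is the set $A$ enlarged by a bounded number of cells. We write
$$\|u\|_A=\|1_A\mathcal Wu\|,$$
and say that $u$ *lives in* $A$ if $\|u\|_{A^c}$ is negligible.

The following facts come from integration by parts in Gaussian integrals, and are used without comment. If $|\partial^\alpha f|\le C_\alpha r^{-|\alpha|}$ and $|\partial^\alpha g|\le C_\alpha\delta^{-|\alpha|}$, the kernels of $\mathcal Wf(x)\mathcal W^*$ and $\mathcal Wg(p)\mathcal W^*$ are negligible beyond one cell. Weyl operators translate $|\mathcal Wu|$. Localization passes between resolutions, and to and from spectral cutoffs of $x$ or $p$, after enlargement by the cells involved.

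### 2.4 Solutions as measures on paths

Fix a partition $a$, possibly with a single cluster. A *path* for $H_a$ is an absolutely continuous curve $\gamma=(x,v)$ such that
$$|\dot x-v|\le C\delta,\qquad m_i\dot v_i=\sum_kf_{ik},\qquad f_{ik}=-f_{ki},\qquad |f_{ik}|\le C\langle x_i-x_k\rangle^{-2},$$
with $f_{ik}=0$ between different clusters of $a$. At fine resolution, the bound on $f_{ik}$ is required only for $|x_i-x_k|\ge Cr$, and we require in addition that $|v|\le C/\delta$.

**Lemma 1.** *Let $i\partial_t\varphi=H_a\varphi+g$ on $[0,T']$, with $T'\le T^C$. At fine resolution, assume that $\varphi$ has momenta at most $C/\delta$. There is a measure $\mathbb P$ on paths, which may die before time $T'$, of mass at most $\|\varphi(0)\|^2$, such that up to negligible errors*

1. $\|\varphi(0)\|_A^2\le\mathbb P(\gamma(0)\in A^+)$;
2. $\mathbb P(\gamma(t)\in A)\le\|\varphi(t)\|_{A^+}^2$;
3. *the measure of the paths that die at a time $t$ with $\gamma(t)\in A_t$ is at most* $2\int\|\varphi\|_{A_t^+}\|g\|_{A_t^+}\,dt$.

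*If $g=0$, the first inequality holds at every time.*

*Proof.* If $G$ is the suitably normalized window, then
$$\rho_0(x,v):=|\mathcal W\varphi|^2=\iint\varphi(x')\overline{\varphi(x'')}\,G(x'-x)G(x''-x)\,e^{-iv\cdot(x'-x'')}\,dx'dx''.$$
We compute $\partial_t\rho_0$. The kinetic energy contributes $-\operatorname{div}_x\operatorname{Re}(\overline{\mathcal W\varphi}\,\mathcal Wp\varphi)$. For a potential $V$ we have
$$V(x')-V(x'')=(x'-x'')\cdot\tilde V,\qquad \tilde V=\int_0^1\nabla V\big(x''+\theta(x'-x'')\big)\,d\theta .$$
So $V$ contributes $\operatorname{div}_v$ of the same double integral with the extra factor $\tilde V$. For a pair potential, this current has the direction of equal and opposite forces on that pair.

At fine resolution, split $V_{ik}$ smoothly into a near part, supported in $|x_i-x_k|\le2r$, and a far part, vanishing for $|x_i-x_k|\le r$. At coarse resolution the whole potential is the far part. Insert $\varphi=\mathcal W^*\mathcal W\varphi$ and integrate by parts. Measuring phase space distances in units of the Gaussian widths, we get for every $n$
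$$|\text{kinetic current}-v\rho_0|\le C_n\delta\,\rho_0*\langle\cdot\rangle^{-n},\qquad |\text{far current}|\le \frac{C_n\,\rho_0*\langle\cdot\rangle^{-n}}{(r+|x_i-x_k|)^{2}}.$$
The near current has $L^1$ norm at most $T^C$. It is negligible in $L^1$ outside $\{|x_i-x_k|\le3r,\ |v|\le C/\delta\}$.

Let $k(z)$ be the probability density proportional to $\exp(-\langle z/h\rangle)$ in the same units. It has negligible mass outside a cell, and $k(z+z')\le e\,k(z)$ for $|z'|\le h$. Convolve the equation with $k$, and put $\rho=\rho_0*k$. In the currents, truncate $\langle\cdot\rangle^{-n}$ at distance $h$, truncate $k$ smoothly at one cell, and restrict the near current to the region above. At fine resolution, also cut off all $v$-currents smoothly at $|v|\sim C/\delta$. The discarded currents have negligible divergence in $L^1$, since the derivative falls on $k$. We obtain
$$\partial_t\rho+\operatorname{div}(\mathbf b\rho)=s,\qquad |s|\le2|\mathcal W\varphi\,\mathcal Wg|*k+(\text{negligible in }L^1).$$
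The field $\mathbf b$ is smooth in $(x,v)$. Its integral curves are paths, provided at fine resolution that they start in $|v|\le C/\delta$.

Start these curves with distribution $\rho(0)$ and kill them at rate $s_-/\rho$. Here $\rho>0$ unless $\varphi(t)=0$, and in that case all curves have died by time $t$. By Liouville's formula, the surviving density is at most $\rho(t)$ and the density of deaths is at most $s_-$. This proves the three claims. If $g=0$, only negligible mass dies, so the surviving density equals $\rho(t)$ up to negligible mass. ∎

## 3 Classical paths

### 3.1 Bounded velocities

**Lemma 2.** *Along a coarse path, $|v(t)-v(s)|\le C\delta$ for all $s,t$.*

*Proof.* We show by induction on $n$ that the velocities of $n$ particles oscillate by at most $C_nR$. Here $R$ is large, $|\dot x_i-v_i|\le R$, and external forces of total impulse at most $R$ are allowed. The case $n=1$ is clear.

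Let $A$ be a large constant. If all relative velocities stay below $AR$, the claim follows from the near conservation of total momentum. Otherwise there are a time, a unit vector $e$ and a splitting into two groups such that $e\cdot(v_i-v_k)\ge AR/n$ for all $i$ in the first group and $k$ in the second.

Consider the maximal interval around this time on which these quantities exceed $AR/(2n)$. There $e\cdot(x_i-x_k)$ increases at speed at least $R$. The groups therefore exchange an impulse of at most $C/R\le R$. By induction, the velocities oscillate by at most $2C_{n-1}R$ on the interval. For large $A$, the interval is then the whole time axis. ∎

Lemmas 1 and 2, applied in both time directions, give the following.

**Corollary 3.** *Let $\varphi$ solve the equation for $H$ or $H_a$, and let $\varphi(s)$ live in $A$ at coarse resolution. For $|t-s|\le T^C$, the vector $\varphi(t)$ lives in the set of $(x,v)$ such that*
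$$|v-v'|\le C\delta,\qquad |x-x'|\le(|v'|+C\delta)|t-s|+C\qquad\text{for some }(x',v')\in A.$$
*If $|v_i-v_k|\ge K\gg\delta$ on $A$, then on such a time interval*
$$\int\|\langle x_i-x_k\rangle^{-\mu/2}\varphi(t)\|^2dt\le CK^{-1}\|\varphi\|^2 .$$

### 3.2 Few linear pieces

For the rest of Section 3 the resolution is fine, and paths are defined on intervals of length at most $T^C$. Put
$$\Lambda=1/\delta,\qquad \eta=\delta^{1/2},\qquad \tau_0=\Lambda^4,\qquad u(t)=\frac{x(t+\tau_0)-x(t)}{\tau_0}.$$
Thus $u$ is the derivative of the moving average $\bar x$ of $x$ over $[t,t+\tau_0]$, and $|\bar x-x|\le C\Lambda^5$.

**Proposition 4.** *The time interval of a path can be cut into at most $(\log T)^C$ pieces. Each piece either has length at most $\Lambda^8$, or $u$ oscillates by at most $\delta^{2/3}$ on it.*

*Proof.* We use induction on the number of particles. External forces of total impulse $O(\delta)$ are allowed, since they can be absorbed in $\dot x-v$. The centre of mass has constant velocity up to $O(\delta)$, so we work with relative coordinates.

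*Step 1: approximate convexity.* Let $\phi_0(x)=\sum_{i<k}m_im_k|x_i-x_k|$ and $\phi=\phi_0+\lambda$, where $\lambda$ is a linear functional of small fixed norm. By Jensen's inequality,
$$\phi(x)-\phi(x_a)\ge c|x^a|\quad\text{for every partition }a.\tag{1}$$
We claim that on any interval of length $\tau\ge\tau_0$, the function $\phi(x(t))$ is within $C\delta\tau$ of a convex function.

Put $\ell=\delta\tau$. Let $\tilde x$ start with the position and velocity of the path, and be accelerated only by those $f_{ik}$ with $|x_i-x_k|\le\ell$. Then $|\tilde x-x|\le C\delta\tau+C\tau^2\ell^{-2}\le C\ell$. So the retained forces act only on pairs with $|\tilde x_i-\tilde x_k|<C_1\ell$. Define
$$\Phi(x)=\max_a\big(\phi(x_a)+A^{N-\#a}\ell\big).$$
By (1), $|\Phi-\phi|\le C\ell$, and a maximizing $a$ satisfies $|x^a|\le CA^{N-\#a}\ell$.

Suppose that two particles within distance $C_1\ell$ lie in different clusters of a maximizer. Merging these clusters changes $\phi(x_a)$ by at most $CA^{N-\#a}\ell$ and multiplies the second term by $A$. For large $A$ this contradicts maximality.

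Hence, if $a$ is a maximizer at time $t$, the curve $\tilde x_a$ is affine near $t$. The continuous function $\Phi(\tilde x(\cdot))$ is therefore touched from below at each point by a locally convex function. It is convex, which proves the claim.

*Step 2: one slope controls all velocities.* By Step 1, the slope of $\phi(x(\cdot))$ over $[t,t+\tau]$ is at most its slope over $[t,t+\tau']$ plus $C\delta$, whenever $\tau_0\le\tau\le\tau'\le2\tau$. The reversed inequality holds for intervals with a common right endpoint. Iterating $O(\log T)$ times shows that for $t<t'$ the slope over $[t,t+\tau_0]$ is at most the slope over $[t',t'+\tau_0]$ plus $C\delta\log T$.

Let $B(t)$ be the slope of $\phi_0(x(\cdot))$ over $[t,t+\tau_0]$. Varying $\lambda$ gives
$$|u(t')-u(t)|\le C\big(B(t')-B(t)\big)+C\delta\log T\qquad(t<t').\tag{2}$$

*Step 3: induction.* By (2), $B$ is nondecreasing up to $C\delta\log T$. Cut time into $O(\log T)$ intervals, on each of which either $|B|\le4\delta^{3/4}$, or $B$ has constant sign and $\beta\le|B|\le4\beta$ for some $\beta\ge\delta^{3/4}$. In the first case (2) gives the result.

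In the second case, the moving average of $\phi_0(x)$ is monotone with speed comparable to $\beta$. It is below $\Lambda^7$ for a time at most $\Lambda^8$. Cut the remaining time into $O(\log T)$ intervals on which it lies in some $[R,2R]$. Each has length at most $R/\beta$. On such an interval $|\bar x|\le CR$, and $u$ is constant up to $C\beta$ by (2). So $\bar x$ travels a distance at most $CR$.

Cut once more into boundedly many intervals on which $x$ moves by a small multiple of $R$. On each of them, extended by $\tau_0$, the particles form two groups at distance at least $cR$. The groups exchange an impulse of at most $C(R/\beta+\tau_0)R^{-2}\le\delta$. Apply the induction hypothesis to both groups and superpose the two subdivisions. ∎

Call a set $G$ *apart* if it is at distance at least $\Lambda^6$ from all other particles that interact with it. If $G$ is apart at time $t$, it stays at a comparable distance for a time $\tau_0$. Hence
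$$u_G(t)=v_G(t)+O(\delta).\tag{3}$$

**Corollary 5.** *Let $\rho\ge\Lambda^9$ and $\nu\ge c\eta$. The total time during which two sets $G,G'$ are apart and satisfy*
$$|x_G-x_{G'}|\le\rho,\qquad |v_G-v_{G'}|\ge\nu$$
*is at most $(\log T)^C\rho/\nu$. If these conditions hold on $A^+$, the same bound holds for $\int\|\varphi(t)\|_A^2dt$, for any solution with $\|\varphi\|\le1$ and momenta at most $C\Lambda$.*

*Proof.* We may assume $\nu\le C\Lambda$, so the short pieces contribute an admissible amount. On any other piece containing such a time, (3) shows that $\bar x_G-\bar x_{G'}$ advances in a fixed direction at speed at least $\nu/2$. The last assertion follows from Lemma 1. ∎

### 3.3 Motion without emissions

Fix an integer $j\ge0$ and define
$$\eta_n=D^n\eta,\qquad \ell_1=\Lambda^{10},\qquad\ell_{n+1}=\ell_n^{\,b},\qquad \ell_n^-=\Lambda^j\ell_n,\qquad\ell_n^+=\Lambda^{j+3}\ell_n .$$
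The constant $D\ge2$ is fixed in the next proof. The exponent $b$ is large compared with $j$ and is fixed in Section 5.

Consider a path for $H_a$ and a cluster $S$ of $a$. A set $G\subseteq S$ of $n$ particles is *tight* if its diameter is at most $\ell_n^-$. It is *isolated* if its distance to $S\setminus G$ is at least $\ell^-_{n+1}/2$.

**Definition 6.** An *emission of size $n$ in $S$* is a time interval of length $\ell_n$, at each time of which the following holds. There are disjoint nonempty sets $F,F'\subseteq S$, partitions of $F$ and of $F'$, and a unit vector $e$, such that:

- $F\cup F'$ has $n$ elements, is isolated, and has diameter at most $\ell_n^+$;
- each member $G$ of the two partitions has diameter at most $\ell^+_{|G|}$;
- for all $i\in F$, $k\in F'$ and all members $G\subseteq F$, $G'\subseteq F'$,
$$e\cdot(x_i-x_k)\ge2\ell_n,\qquad e\cdot(v_G-v_{G'})\ge2\eta_n.\tag{4}$$

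**Proposition 7.** *Suppose that at time $0$ the set $S$, of size $n$, is partitioned into tight sets $G$ with $e\cdot v_G\le\alpha$. If no emission in $S$ is completed during $[0,\tau]$, then*
$$\max_{i\in S}e\cdot x_i(\tau)\le\max_{i\in S}e\cdot x_i(0)+\alpha\tau+C(\eta_n\tau+\ell_n^+).$$
*The constant $C$ is independent of $D$, $j$ and $b$.*

*Proof.* A *block* is a single particle, or a set $G$ that was tight at some time and has since been isolated, with diameter below $\ell^+_{|G|}$. In the absence of emissions we prove the following by induction on $m$.

> $(B_m)$ When a block $G$ of size $m$ reaches diameter $\ell_m^+$, it can be partitioned into smaller blocks $G'$ with $|v_{G'}-v_G|\le9N\eta_m$.

*Step 1: an evolving partition.* Assume $(B_2),\dots,(B_m)$. Let $S'$ be $S$ or an isolated subset, and start from a partition of $S'$ into tight sets. Whenever a union of members is tight, merge them. Whenever a member reaches its maximal diameter, split it as in $(B_{|G|})$. We use this process only when all members have size at most $m$.

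Two members $G,G'$ are always at distance at least $\ell^-_{|G|+|G'|}/2$. Thus members are blocks and are apart. A set must become tight again between two of its splittings, so there are finitely many events.

*Step 2: a maximum principle.* Run the process on $[0,\tau]$, and suppose that $S'$ receives a total external impulse of at most $\delta$. Fix $t_*\in\{0,\tau\}$. If $i$ belongs to the member $G$, put
$$q_i=\tau^{-1}e\cdot\big(x_G+(t_*-t)v_G\big).$$
With $\lambda=20N(\eta_m+\ell_m^+/\tau)$ and $q_*=\max_iq_i(0)$, we claim that
$$\max_iq_i(t)\le q_*+C\lambda.\tag{5}$$
Consider
$$g=\max_{Y\subseteq S'}\Big[\sum_{i\in Y}m_i(q_i-q_*)-A\lambda M_Y(M_{S'}-M_Y)\Big],\qquad A=1/\min_im_i.$$
Initially $g=0$. Compare a maximizer $Y$ with $Y\setminus\{i\}$ and with $Y\cup\{k\}$. This gives
$$q_i-q_k\ge A\lambda(m_i+m_k)>\lambda\qquad(i\in Y,\ k\notin Y).$$
So a maximizer never separates two particles whose values differ by at most $\lambda$.

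A merger or splitting preserves $\sum m_iq_i$ over the set involved, and leaves values in that set within $\lambda$ of each other. A maximizer after the event does not cut the set. Hence $g$ does not increase.

Between events, $\dot g$ is almost everywhere the derivative of the bracket at a maximizer. The external forces and the error $\dot x-v$ contribute $O(\delta)$ in total. The forces between members $G,G'$ are of three kinds.

- If $|v_G-v_{G'}|\ge\eta$, Corollary 5 bounds their total impulse by $\sum_\rho(\log T)^C\rho^{-1}\eta^{-1}\le\delta$. The sum is over dyadic $\rho\ge c\ell_2$.
- If $|x_G-x_{G'}|\ge\eta\tau$, their total impulse is at most $C\tau/(\eta\tau\ell_2)\le\delta$.
- Otherwise the values of $q$ on $G$ and $G'$ differ by at most $2\eta\le\lambda$. A maximizer does not separate them, so these forces cancel.

Thus $g\le C\delta$. Taking $Y=\{i\}$ proves (5).

*Step 3: proof of $(B_m)$.* Assume the statements for smaller sizes. Let $G$ reach diameter $\ell_m^+$ at time $t_1$. Go back to the last time at which $G$ was tight, or to $t_1-\Lambda\ell_m^+$ if that is later. Rename this interval $[0,\tau]$. Then
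$$c\,\ell_m^+/\Lambda\le\tau\le\Lambda\ell_m^+,$$
and the initial diameter of $G$ is $O(\delta\tau)$. Since $G$ is isolated, it receives an external impulse of at most $\delta$.

Run the process in $G$, starting from single particles and never merging all of $G$. Apply (5) with $t_*=0$, in all directions. For any two members and $t\in[\tau/2,\tau]$ we obtain
$$v_{G'}-v_{G''}=\frac{x_{G'}-x_{G''}}{t}+O(\eta_{m-1}).$$
The implied constant is independent of $D$. Fix $D$ so large that the error is at most $\eta_m$.

If $\ell_m^+/\tau\le8m\eta_m$, the members at time $\tau$ satisfy $(B_m)$. Otherwise, let $e$ be the direction of a diameter of $G$. The numbers $e\cdot x_i(\tau)$ have a gap of at least $\ell_m^+/m$, which divides $G$ into $F$ and $F'$. During the last $\ell_m$ units of time the gap exceeds $\ell_m^+/(2m)$, and no member straddles it. The displayed relation then gives (4). This is an emission, contrary to the hypothesis.

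Finally, run the process on $S$ and apply (5) with $t_*=\tau$. ∎

## 4 Outgoing waves

Let $a=\{F,F',F''\}$, where $F''$ may be empty. We call these sets the *groups*. Put $y=x_F-x_{F'}$ and $\xi=v_F-v_{F'}$, and use the same letters for the corresponding operators.

The propagator $U_a$ is the tensor product of the free evolution of $y$ with a propagator in the orthogonal variables. In particular it commutes with rotations of $y$. If $G,G'$ lie in different groups, then
$$x_G-x_{G'}=c_0y+z,\qquad v_G-v_{G'}=c_0\xi+\zeta,\tag{6}$$
where $c_0\ne0$ is a constant and $z,\zeta$ depend only on the orthogonal variables.

Fix $\kappa\in(0,1/30]$ with $\mu(1-\kappa)\ge1+\kappa$. A constant $\varepsilon\ll\kappa$ is fixed below. In this section the large parameter is $\sigma$. We put $\ell=\sigma^{1-\kappa}$ and use the fine resolution with $\delta=\sigma^{-2\kappa}$.

**Definition 8.** A solution $w$ for $H_a$ is *outgoing of age $\sigma$* on a time interval if the following holds there, up to negligible errors. Its angular momentum in $y$ is at most $\sigma^\varepsilon$, and it lives in
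$$O=\{|v|\le\sigma^\varepsilon,\ |\xi|\ge\sigma^{-\varepsilon},\ |y-\tau\xi|\le\ell\text{ for some }\tau\in[\sigma,8\sigma]\}.$$

Let $\chi\in C_c^\infty$ equal $1$ on the unit ball, with $0\le\chi\le1$. Let $\chi_0$ be smooth, with $\chi_0=0$ on $|\xi|\le1/4$ and $\chi_0=1$ on $|\xi|\ge1/2$. For parameters $L\ge1/\eta'\ge1$ define
$$Q_\tau=\chi\big((y-\tau\xi)/L\big)\,\chi_0(\xi/\eta').$$
If $f$ is a solution for $H_a$, so are $Q_{t-s}f(t)$ and $Q_{t-s}^*f(t)$. The local smoothing estimate for the free Schrödinger equation gives
$$\int_{\mathbb R}\|Q_\tau u\|^2d\tau\le C(L/\eta')\|u\|^2.\tag{7}$$

**Remark 9.** Suppose that $L\le\sigma^{\varepsilon/3}$, and that $f$ has momenta at most $L$ at some time within $O(\sigma)$ of $s$. Then $Q^*_{t-s}f(t)$ is outgoing of age $\sigma$ for $t-s\in[\sigma,8\sigma]$. Indeed, its momenta stay below $\sigma^{\varepsilon/2}$ by Corollary 3. Its angular momentum is conserved and can be bounded at time $s$, when $y$ is localized. Superpositions of such waves are also outgoing.

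We next define a cutoff that keeps the groups separated. Let $\theta\ge0$ be smooth, equal to $1$ on $|\cdot|\le1/2$ and supported in the unit ball. Let $0\le\chi_1\le1$ be smooth, with $\chi_1(0)=1$ and $\chi_1(s)=0$ for $s\ge\min m_im_k$. Set
$$J_\sigma(x)=\chi_1\Big(\sum m_im_k\,\theta\big((x_i-x_k)/\ell\big)\Big),$$
where the sum is over pairs in different groups. Then $J_\sigma=0$ if some such pair is within $\ell/2$, and $J_\sigma=1$ if all are at least $\ell$ apart.

**Proposition 10.** *Let $\Psi$ be a solution for $H$ on an interval of length at most $\sigma^C$, with $\|\Psi\|\le1$ and momenta at most $\sigma^\kappa$. There is a function $m_\sigma\ge0$ with $\int m_\sigma\le1$ and the following property. If $w$ is outgoing of age $\sigma$ on $[t_1,t_2]$, with $\sigma\le t_2-t_1\le4\sigma$, then up to negligible errors*
$$\big|\langle\Psi,J_{2\sigma}w\rangle(t_2)-\langle\Psi,J_\sigma w\rangle(t_1)\big|\le\sigma^{-\varepsilon}\|w\|\Big(\int_{t_1}^{t_2}m_\sigma\Big)^{1/2}.\tag{8}$$
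*Moreover, $\|(1-J_\sigma)w(t)\|$ and $\|(1-J_{2\sigma})w(t)\|$ are at most $\sigma^{-\varepsilon}\|w\|$ on this interval.*

*Proof.* *Step 1: the derivative.* Let $J(t)$ interpolate linearly between $J_\sigma$ and $J_{2\sigma}$. Then
$$\frac d{dt}\langle\Psi,Jw\rangle=\big\langle\Psi,\big(\partial_tJ+\nabla J\cdot p-\tfrac i2\Delta J+iI_aJ\big)w\big\rangle.$$
The vector on the right lives in
$$\mathcal D=\{\text{groups at mutual distance}\ge\ell/4,\ |y|\le\sigma^{1+2\varepsilon},\ |\xi|\ge\sigma^{-\varepsilon}/2,\ |v|\le2\sigma^\varepsilon\}.$$
The terms $\Delta J$ and $I_aJ$ are $O(\sigma^{-1-\kappa})$. On $\mathcal D$ we may replace $\mathcal W\,\nabla J\cdot p$ by $(\nabla J\cdot v)\mathcal W$. The error is $O(\delta/\ell+r\sigma^\varepsilon/\ell^2)$, which is again $O(\sigma^{-1-\kappa})$.

Divide each group into *components* by joining particles within distance $\delta^{-7}$. Let $B$ be the set where two particles of different groups are within $3\ell$. For dyadic $\nu$ between $\ell/\sigma$ and $C\sigma^\varepsilon$, let $B_\nu$ be the set where two components in different groups satisfy
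$$|x_G-x_{G'}|\le4\ell,\qquad \nu\le|v_G-v_{G'}|\le2\nu .$$
In $\nabla J\cdot v$, replace the position of each particle in $\nabla\theta$ by the centre of its component. The error is at most $C\sigma^\varepsilon\delta^{-7}\ell^{-2}\le\sigma^{-1}$. Because of the weights $m_im_k$, only the differences $v_G-v_{G'}$ remain. Hence
$$\Big|\frac d{dt}\langle\Psi,Jw\rangle\Big|\le C\|\Psi\|_{\mathcal D}\big(\sigma^{-1-\kappa}\|w\|+\sigma^{-1}\|w\|_B\big)+C\sum_\nu\frac\nu\ell\,\|\Psi\|_{\mathcal D\cap B_\nu}\|w\|_{B_\nu}.\tag{9}$$

Corollary 5 gives $\int\|\Psi\|^2_{\mathcal D}\le\sigma^{1+4\varepsilon}$ and $\int\|\Psi\|^2_{\mathcal D\cap B_\nu}\le\sigma^{\varepsilon}\ell/\nu$. We can therefore take
$$m_\sigma=\sigma^{-5\varepsilon}\Big(\sigma^{-1}\|\Psi\|_{\mathcal D}^2+\sum_\nu\frac\nu\ell\|\Psi\|^2_{\mathcal D\cap B_\nu}\Big).$$

*Step 2: averaging over rotations.* Project $w$ onto angular momenta at most $\sigma^\varepsilon$. For $\omega\in SO(d)$ acting on $y$, the components of $\omega\mapsto1_A\mathcal W\omega w$ lie in a translation invariant space of functions on $SO(d)$ of dimension at most $\sigma^{C\varepsilon}$. In such a space, the squared supremum norm is at most the dimension times the squared $L^2$ norm. Since the window is isotropic,
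$$\|w\|_A^2\le\sigma^{C\varepsilon}\int\pi_A\,|\mathcal Ww|^2 .\tag{10}$$
Here $\pi_A(x,v)$ is the Haar measure of the rotations of $(y,\xi)$ that carry $(x,v)$ into $A$.

On $O^+$ we have $|y|\ge\sigma^{1-\varepsilon}/2$. By (6), and because $d\ge2$, both $\pi_{B^+}$ and $\pi_{B_\nu^+}$ are at most $C\sigma^\varepsilon\ell/\sigma$ there. In particular,
$$\|w\|_B^2\le\sigma^{C\varepsilon}(\ell/\sigma)\|w\|^2.\tag{11}$$
This proves the last assertion of the proposition.

*Step 3: a target cannot follow the wave.* We claim that
$$\int_{t_1}^{t_2}\|w\|^2_{B_\nu}\,dt\le\sigma^{C\varepsilon}\,\frac\ell\sigma\,\frac{(\ell\sigma)^{1/2}}{\nu}\,\|w\|^2.\tag{12}$$
Apply Lemma 1 to $w$. By (10), it suffices to show that a path for $H_a$ spends a time at most $\sigma^{C\varepsilon}(\ell\sigma)^{1/2}/\nu$ in $O^+\cap\{\pi_{B_\nu^+}>0\}$.

At such a time there are sets $G,G'$ that are apart, and a rotation $\omega$, such that in the notation (6)
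$$|c_0\omega y+z|\le5\ell,\qquad |\Delta|\ge\nu/2,\qquad\text{where }\Delta=c_0\omega\xi+\zeta .$$
Fix $G,G'$ and a piece from Proposition 4. The short pieces contribute an admissible amount. On any other piece, let $t_0$ be one such time, and let $y,\xi,z,\zeta,\omega,\Delta$ denote the values at $t_0$. By (3) and $\delta^{2/3}\sigma\le\ell$, on the part of this piece in $[t_1,t_2]$ we have
$$y(t_0+s)=y+s\xi+O(\ell),\qquad z(t_0+s)=z+s\zeta+O(\ell).$$
Also $y=\tau\xi+O(\ell)$ for some $\tau\in[\sigma,8\sigma]$. Therefore
$$|z(t_0+s)|^2-|c_0y(t_0+s)|^2=P(s)+O(\sigma^{1+\varepsilon}\ell),$$
where
$$P(s)=s^2|\Delta|^2-2s(s+\tau)\,c_0\,\omega\xi\cdot\Delta.$$

At every other such time, $|z|$ and $|c_0y|$ differ by at most $5\ell$. So $|P(s)|\le C\sigma^{1+\varepsilon}\ell$ at those times. But $P$ is a quadratic polynomial with $P(-\tau)\ge\sigma^2\nu^2/4$. By the Remez inequality, this sublevel set has measure at most $C\sigma(\sigma^\varepsilon\ell/(\sigma\nu^2))^{1/2}$ in $|s|\le8\sigma$. There are only $(\log\sigma)^C$ pieces, and (12) follows.

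*Step 4: conclusion.* Integrate (9), and use the Cauchy–Schwarz inequality with (11) and (12). Apart from the factor $\sigma^{C\varepsilon}\|w\|(\int m_\sigma)^{1/2}$, the three kinds of terms are bounded by
$$\sigma^{-\kappa},\qquad(\ell/\sigma)^{1/2},\qquad(\ell/\sigma)^{1/4}.$$
The last bound is independent of $\nu$. Since $\ell/\sigma=\sigma^{-\kappa}$, a sufficiently small $\varepsilon$ gives (8). ∎

**Corollary 11.** *The operators $W_a$ exist for all partitions. Suppose that $a=\{F,F',F''\}$, and that $w$ is outgoing of age $\sigma$ on $[2\sigma,8\sigma]$ for every $\sigma\ge\sigma_1$, with uniform error bounds. Then*
$$\|W_aw(0)-U(0,t)w(t)\|\le C\sigma_1^{-\varepsilon}\|w\|+O(\sigma_1^{-\infty})\qquad(t\ge2\sigma_1).\tag{13}$$

*Proof.* By Corollary 3, the vector $U(0,3\sigma)w(3\sigma)-U(0,2\sigma)w(2\sigma)$ has momenta at most $C\sigma^\varepsilon$. Its norm can therefore be tested against solutions as in Proposition 10. That norm is at most $C\sigma^{-\varepsilon}\|w\|+O(\sigma^{-\infty})$. Summing over a geometric sequence of times gives (13), with a limit along that sequence. Proposition 10 also compares any two times whose difference lies in $[\sigma,4\sigma]$ within $[2\sigma,8\sigma]$, so the full limit exists.

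By Remark 9, the hypothesis holds if the Fourier transform of $w(0)$ is smooth and compactly supported in $\{\xi\ne0\}$. Such vectors are dense, so $W_a$ exists for these partitions. Every other proper partition refines one with two clusters, and the chain rule with induction on $N$ completes the proof. ∎

## 5 Arbitrary time dependence

Let $\mathcal H_0$ be the orthogonal complement of the ranges of all $W_a$ with $a$ proper.

**Theorem 12.** *Under Assumption 1 there is $\varepsilon_0>0$ such that, for every $\psi\in\mathcal H_0$,*
$$\lim_{T\to\infty}\ \sup_{0\le t\le T}\big\|1(|x|\ge T^{1-\varepsilon_0})\,U(t,0)\psi\big\|=0.$$

The proof occupies this section. The idea is that an emission puts a state into the range of some $W_a$. For $\psi\in\mathcal H_0$ emissions are therefore improbable, and Proposition 7 applies. Fix a unit vector $\psi\in\mathcal H_0$. We first show that it has almost no high momenta.

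**Lemma 13.** *For every $A$, $\ \|1(|p|\ge K)\chi(x/K^A)\psi\|=O(K^{-\infty})$.*

*Proof.* Take $T=K$ and the coarse resolution $\delta=K^{1/2}$. Let
$$\Omega_j=\{|x|\le K^{A_j},\ 2^{-j}K\le|v|\le2^jK\}.$$
Given $A_j$ and $n$, we find $A_{j+1}$ such that
$$\|\psi\|_{\Omega_j}\le CK^{-1/2}\|\psi\|_{\Omega_{j+1}}+CK^{-n}.\tag{14}$$
Iterating (14) and summing over dyadic momenta proves the lemma.

The total momentum vanishes. So $\Omega_j$ is a union of boundedly many sets $\Omega$, on each of which $e\cdot(v_i-v_k)\ge cK$ for a fixed $e$, a fixed $F$, and all $i\in F$, $k\notin F$. Put $a=\{F,F^c\}$ and $u=\mathcal W^*1_\Omega\mathcal W\psi$. Then $\|u\|\le\|\psi\|_\Omega$ and
$$\|\psi\|_\Omega^2=\langle u,\psi\rangle=\langle u-W_au,\psi\rangle.$$

Multiplying $u$ by $\chi_0(\xi)$ changes it negligibly. Since $u$ has Gaussian tails, (13) then applies with $\sigma_1$ a large power of $K$. Thus, with $t=2\sigma_1$, we may replace $u-W_au$ by $u'=u-U(0,t)U_a(t,0)u$, at the cost of $O(K^{-2n})$.

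By Corollary 3, $u'$ lives in $\Omega_{j+1}$ for large $A_{j+1}$. The second part of that corollary gives
$$\|u'\|^2\le2\int_0^t|\langle U(s,0)u,I_aU_a(s,0)u\rangle|\,ds\le CK^{-1}\|u\|^2 .$$
This proves (14). ∎

Now let $\Lambda=T^{\varepsilon_1}$, and use the fine resolution $\delta=1/\Lambda$ with the notation of Section 3. The parameter $j$ will stay below $5N+2$. We first choose $b$ large, and then choose $\varepsilon_1$ so small that $\ell_{N+1}\le T^{1/2}$. Exponents written $\Lambda^C$ do not depend on $b$. Define
$$\Psi(t)=U(t,0)\,\chi(p/\Lambda)\,\chi(x/T^3)\,\psi .$$
Then $\Psi(0)\to\psi$ as $T\to\infty$. By Corollary 3, $\Psi(t)$ has momenta at most $C\Lambda$. By Lemma 13,
$$\langle\Psi(0)-\psi,u\rangle\text{ is negligible whenever $u$ lives in }|x|\le T^3/2.\tag{15}$$

For a dyadic interval $I=[k\sigma,(k+1)\sigma]$, put $t_I=(k+2)\sigma$. From now on $Q_\tau$ is taken with $\eta'=\eta$.

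**Lemma 14.** *Let $a=\{F,F',F''\}$. Let $\sigma_0\le T$ be a power of two, let $\Lambda^2\le L$ and $L/\eta\le\sigma_0^{\varepsilon/3}$, and let $T'\le CT$. For $s\in[0,T']$, let $f_s$ be a solution for $H_a$ with $\|f_s\|\le1$, which at some time in $[0,CT]$ lives in $\{|x|\le T^2,\ |v|\le C\Lambda\}$. Put*
$$w_I(t)=\int_{I\cap[0,T']}Q_{t-s}^*f_s(t)\,ds.$$
*Then, for large $T$ and up to a negligible error,*
$$\Big|\sum_{|I|=\sigma_0}\langle\Psi,J_{\sigma_0}w_I\rangle(t_I)\Big|\le\Big(\int\|f_s\|^2ds\Big)^{1/2}.$$

*Proof.* By Corollary 3, after a negligible change, $f_s(s)$ has momentum support in $|p|\le L$. Let $\Sigma(\sigma)$ be the same sum over intervals of length $\sigma$, with the cutoff $J_\sigma$.

If $I^*$ is the parent of $I$, then $t_{I^*}-t_I$ equals $\sigma$ or $2\sigma$. By Remark 9, $w_I$ is outgoing of age $\sigma$ on $[t_I,t_{I^*}]$. These intervals have bounded overlap. The dual form of (7) gives
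$$\|w_I\|^2\le C(L/\eta)\int_I\|f_s\|^2ds.$$
Proposition 10 and the Cauchy–Schwarz inequality now yield
$$|\Sigma(2\sigma)-\Sigma(\sigma)|\le C\sigma^{-\varepsilon}(L/\eta)^{1/2}\Big(\int\|f_s\|^2ds\Big)^{1/2}.$$

Continue up to the first $\sigma_1\ge\max(T,T')$. Then there is a single wave $w$, and
$$\Sigma(\sigma_1)=\langle\Psi(0),U(0,2\sigma_1)w(2\sigma_1)\rangle+O(\sigma_1^{-\varepsilon}\|w\|).$$
By Corollary 3 and (15), we may replace $\Psi(0)$ by $\psi$. By (13), we may then replace the second vector by $W_aw(0)$, which is orthogonal to $\psi$. Summing over $\sigma$ proves the lemma. ∎

Let $E(n,j)$ be the set of $(x,v)$ with $|x|\le\Lambda^jT$ for which there are $F,F',e$ and partitions of $F$ and $F'$ such that:

- $|F\cup F'|=n$, and the distance from $F\cup F'$ to the remaining particles is at least $\Lambda^{-j}\ell_{n+1}$;
- $F\cup F'$ has diameter at most $\Lambda^j\ell_n$, and each member $G$ has diameter at most $\Lambda^j\ell_{|G|}$;
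- the inequalities (4) hold without the factors $2$.

**Proposition 15.** *Put $\mu'=\min(\mu,2)$. For $2\le n\le N$, $\ 0\le j\le5(N-n+1)$ and $T'\le CT$,*
$$\frac1{\ell_n}\int_0^{T'}\|\Psi(s)\|^2_{E(n,j)}\,ds\le\Lambda^C\ell_2^{\,1-\mu'}.$$

*Proof.* We use induction on $n$. It suffices to treat the part $E$ of $E(n,j)$ belonging to fixed $F,F'$. Let $F''$ be the remaining particles and $a=\{F,F',F''\}$. Put $L=\Lambda^{j+2}\ell_n$, and let $\sigma_0$ be a power of two comparable to $\Lambda^{-j-3}\ell_{n+1}$. For large $b$ these satisfy the hypotheses of Lemma 14.

For $s$ in a dyadic interval $I$ of length $\sigma_0$, put $\tau_s=t_I-s\in[\sigma_0,2\sigma_0]$ and
$$\varphi_s(\tau)=Q_\tau\Psi(s+\tau),\qquad g_s(\tau)=Q_\tau I_a\Psi(s+\tau).$$
Then $\varphi_s$ solves the equation for $H_a$ with source $g_s$. Also $\|\Psi(s)\|_E=\|\varphi_s(0)\|_E$ up to a negligible error.

*Step 1: paths.* Apply Lemma 1 to $\varphi_s$, and consider a path starting in $E^+$. Apply Proposition 7, with parameter $j+1$, to $F'$ in direction $e$ and to $F$ in direction $-e$. Enlarging $D$ if necessary, we find that until an emission is completed in $F$ or $F'$,
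$$e\cdot(x_i-x_k)\ge(\ell_n+\eta\tau)/2\qquad(i\in F,\ k\in F').$$
The particles of $F''$ stay at distance at least $\Lambda^2\sigma_0$ from $F\cup F'$, and $\xi$ is constant. So the path remains in the set $R_\tau$ defined by:

- the groups are at mutual distance at least $(\ell_n+\eta\tau)/2$;
- $|\xi|\ge\eta$ and $|v|\le C\Lambda$;
- $|y|\le\Lambda^2(L+\tau)$ and $|x|\le\Lambda^{j+2}T$.

Let $Z_{m,\tau}\subseteq R_\tau$ be the set where the conditions of Definition 6 hold with size $m<n$ in $F$ or $F'$. The path must complete an emission, die in $R_\tau$, or reach $R_{\tau_s}$. An emission of size $m$ lasts for a time $\ell_m$. Lemma 1 therefore gives
$$\|\Psi(s)\|_E^2\le\sum_{m<n}\frac1{\ell_m}\int_0^{\tau_s}\|\varphi_s\|^2_{Z_{m,\tau}^+}d\tau+2\int_0^{\tau_s}\|\varphi_s\|_{R_\tau^+}\|g_s\|_{R_\tau^+}d\tau+\|\varphi_s(\tau_s)\|^2_{R_{\tau_s}^+}.\tag{16}$$
We integrate the three terms over $s$.

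*Step 2: smaller emissions.* Expand $\chi$ in a Fourier integral. Up to a negligible error, $Q_\tau$ is $\chi_0(\xi/\eta)$ followed by an average of Weyl operators. These shift $y$ by at most $\delta\tau$ and $\xi$ by at most $\delta$.

Suppose that a set $A'$ contains all such shifts of $A_\tau^+$, for $\tau$ in some range. We may then replace $u$ by $\mathcal W^*1_{A'}\mathcal Wu$ in $\|Q_\tau u\|_{A_\tau}$. By (7),
$$\int\|Q_\tau u\|^2_{A_\tau}d\tau\le\Lambda^CL\,\|u\|^2_{A'}.\tag{17}$$
A shift of $y$ moves $F$ and $F'$ rigidly, by much less than their separation. For $A_\tau=Z^+_{m,\tau}$ we can thus take $A'=E(m,j+5)$. Change variables from $s$ to $t=s+\tau$. By the induction hypothesis, the first term of (16) contributes at most $\Lambda^CL\,\ell_2^{1-\mu'}$. For $n=2$ this term is absent.

*Step 3: the source.* Divide the range of $\tau$ into $[0,\ell_n]$ and dyadic intervals $[\sigma,2\sigma]$ with $\sigma\ge\ell_n$. On the first interval put $\sigma=\ell_n$. For $A_\tau=R_\tau^+$ we can take
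$$A'=\{\text{groups at mutual distance}\ge\eta\sigma/8,\ |\xi|\ge\eta/2,\ |y|\le\Lambda^C\sigma\}.$$
Corollary 5 gives $\int\|\Psi(t)\|^2_{A'^+}dt\le\Lambda^C\sigma$. Moreover, $\|I_a\Psi\|_{A'}\le C(\eta\sigma)^{-\mu}\|\Psi\|_{A'^+}$. By (17) and the Cauchy–Schwarz inequality, the second term of (16) contributes at most
$$\Lambda^CL\sum_\sigma\sigma^{1-\mu}\le\Lambda^CL\,\ell_n^{1-\mu}.$$

*Step 4: the surviving wave.* Let $\mathcal N^2$ be the integral of the last term of (16). Let $f_s$ be the solution for $H_a$ with
$$f_s(t_I)=\mathcal W^*1_{R^+_{\tau_s}}\mathcal W\varphi_s(\tau_s).$$
Then $\int\|f_s\|^2ds\le\mathcal N^2$. For large $b$, the vector $Q_{\tau_s}^*f_s(t_I)$ lives where $J_{\sigma_0}=1$. Hence $\mathcal N^2=\sum_I\langle\Psi,J_{\sigma_0}w_I\rangle(t_I)$ up to a negligible error. Lemma 14 gives $\mathcal N^2\le2$.

Add the three bounds and divide by $\ell_n$. ∎

*Proof of Theorem 12.* Choose $b$ so that the bound in Proposition 15 is at most $1/\Lambda$. Apply Lemma 1 to $\Psi$ on $[0,T]$, and use Section 3.3 with $j=1$ and $S$ the whole system.

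Outside a set of measure $o(1)$, a path survives and starts with $|x|\le\ell_2$. In particular the whole system is initially tight. During an emission of size $n$, such a path lies in $E(n,5)$, together with its neighbouring cells. By Proposition 15, the paths with an emission have measure $O(1/\Lambda)$.

For all other paths, Proposition 7 with $\alpha=0$ gives $|x(t)|\le C(\eta T+\ell_N^+)$ on $[0,T]$. Since $\eta=T^{-\varepsilon_1/2}$ and $\Psi(0)\to\psi$, the theorem holds with $\varepsilon_0=\varepsilon_1/3$. ∎

## 6 Periodic time dependence

Now let the potentials have period $1$; any other period reduces to this by scaling. Put $\mathcal U=U(1,0)$ and $\mathcal U^a=U^a(1,0)$. Let $P^a$ be the projection onto the closed span of the eigenvectors of $\mathcal U^a$, tensored with the identity on $L^2(X_a)$.

**Theorem 16.** *Let Assumption 1 hold, with periodic potentials. Then*
$$\mathcal H=\mathcal H_{\rm pp}(\mathcal U)\oplus\bigoplus_{a\ \rm proper}\operatorname{Ran}(W_aP^a).$$
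*Equivalently, for every $\psi\in\mathcal H$ there are unique $\psi_a\in\operatorname{Ran}P^a$ such that*
$$\Big\|U(t,0)\psi-\sum_aU_a(t,0)\psi_a\Big\|\to0\qquad(t\to\infty),$$
*where the sum is over all partitions.*

It remains to show that the slow states of Theorem 12 are bound. We use a Mourre estimate averaged over one period. For $u\in L^2([0,1];\mathcal H)$ define
$$\mathfrak m(u)=\int_0^1\big(\|pu\|^2-\langle u,(x\cdot\nabla V)u\rangle\big)dt,$$
$$\mathfrak e_\theta(u)=\inf_{\varphi\in\mathcal H}\Big(\int_0^1\|u(t)-U(t,0)\varphi\|^2dt+\|(\mathcal U-e^{-i\theta})\varphi\|^2\Big).$$
The form $\mathfrak m$ is bounded below, since $x\cdot\nabla V$ is bounded. The form $\mathfrak e_\theta$ is bounded and continuous in $\theta$.

A *$\theta$-sequence* is a sequence of unit vectors with $\mathfrak e_\theta(u_n)\to0$. Let $\varrho(\theta)$ be the infimum of $\liminf\mathfrak m(u_n)$ over such sequences. Equivalently, $\varrho(\theta)$ is the supremum of the numbers $c$ such that $\mathfrak m+C\mathfrak e_\theta\ge c$ for some $C$. In particular $\varrho$ is lower semicontinuous.

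Let $\mathcal P$ be the set of $\theta\in\mathbb R/2\pi\mathbb Z$ for which $e^{-i\theta}$ is an eigenvalue of $\mathcal U$. Let $\mathcal T$ be the union of the corresponding sets for the $\mathcal U^a$ with $a$ proper.

We shall also use the operator $B_R=\operatorname{Re}(\nabla\phi_R\cdot p)$, where $\phi_R=R^2\langle x/R\rangle$. It satisfies
$$i[H,B_R]=p\cdot(\nabla^2\phi_R)p-\langle x/R\rangle^{-1}x\cdot\nabla V+O(R^{-2}),\qquad\langle x/R\rangle^{-3}\le\nabla^2\phi_R\le1.\tag{18}$$

**Lemma 17.** *The set $\mathcal T\cup\mathcal P$ is closed and countable. We have $\varrho\ge0$ everywhere, and $\varrho>0$ outside $\mathcal T\cup\mathcal P$.*

*Proof.* We prove this for each $H^a$ by induction on the partition. The case $X^a=\{0\}$ is trivial. The induction step is the same for every $a$, so we write it for $H$.

*Step 1: the virial identity.* If $\varphi$ is an eigenvector and $u(t)=U(t,0)\varphi$, then $\mathfrak m(u)=0$. To see this, put $\chi_K=\chi(p/K)$. The expectation of the bounded operator $\chi_KB_R\chi_K$ is periodic, so its derivative has mean zero.

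The terms containing $[V,\chi_K]$ vanish as $K\to\infty$, because $K[V,\chi_K]$ is bounded and $K^{-1}B_R\chi_K\to0$ strongly. Hence the right side of (18) has mean zero in $u$. Letting $R\to\infty$ shows first that $u\in L^2([0,1];H^1)$, and then that $\mathfrak m(u)=0$.

*Step 2: weakly null sequences.* Put
$$\tilde\varrho(\theta)=\min_{a\ \rm proper}\ \inf_{k\in X_a}\big(k^2+\varrho^a(\theta-k^2/2)\big).$$
By induction, $\tilde\varrho\ge0$, the set $\mathcal T$ is closed, and $\tilde\varrho>0$ outside $\mathcal T$. We claim that every weakly null $\theta$-sequence has $\liminf\mathfrak m(u_n)\ge\tilde\varrho(\theta)$.

We may assume that $\mathfrak m(u_n)$ is bounded. Then $u_n-U(\cdot,0)\varphi_n\to0$ for a weakly null sequence $\varphi_n$. We can choose $\varphi_n$ bounded in $H^1$, by evolving $u_n$ back from a suitable time. Local compactness gives $R_n\to\infty$ with $1(|x|\le R_n)u_n\to0$.

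Take a quadratic partition of unity at scale $R_n$. It has one function supported in $|x|\le R_n$, and functions $j_a$, for $a$ proper, supported where the clusters of $a$ are at least $cR_n$ apart. Write $\mathfrak m_a$ and $\mathfrak e_{a,\theta}$ for the forms of $H_a$. The IMS formula and Duhamel's formula give
$$\mathfrak m(u_n)\ge\sum_a\mathfrak m_a(j_au_n)+o(1),\qquad \mathfrak e_{a,\theta}(j_au_n)\to0.$$

After a Fourier transformation in $x_a$, the form $\mathfrak m_a+C\mathfrak e_{a,\theta}$ has fibres $k^2+\mathfrak m^a+C\mathfrak e^a_{\theta-k^2/2}$. For $c<\tilde\varrho(\theta)$, a single $C$ makes all fibres at least $c$. This is automatic for large $k$, and follows by compactness for bounded $k$. The claim follows.

*Step 3: conclusion.* By Steps 1 and 2, eigenvalues can accumulate only in $\mathcal T$. Thus $\mathcal T\cup\mathcal P$ is closed and countable.

Let $u$ be a weak limit of a $\theta$-sequence with $\mathfrak m(u_n)$ bounded. Then $\mathfrak e_\theta(u)=0$, so $u$ is zero or comes from an eigenvector. Step 1 gives $\mathfrak m(u_n)=\mathfrak m(u_n-u)+o(1)$. Apply Step 2 to $u_n-u$, and note that $u=0$ if $\theta\notin\mathcal P$. ∎

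*Proof of Theorem 16.* The space $\mathcal H_0$ reduces $\mathcal U$. Suppose that it contains a nonzero vector with continuous spectral measure. The support of this measure is uncountable, so it contains a point $\theta\notin\mathcal T\cup\mathcal P$. By Lemma 17, $\mathfrak m+C\mathfrak e_\theta\ge2c$ for some $C,c>0$. Applying a spectral projection, we obtain a unit vector $\psi\in\mathcal H_0$ with $C\|(\mathcal U-e^{-i\theta})\psi\|^2\le c$.

For large integers $T$, put
$$K=T^{\varepsilon_0/4},\qquad R=T^{1-\varepsilon_0/2},\qquad\Psi(t)=U(t,0)\chi(p/K)\psi .$$
Corollary 3 and the polynomial $H^2$ bound give $\|\Psi(t)\|_{H^1}\le CK$ on $[0,T]$. So the expectation of $B_R$ is $O(RK)=o(T)$.

Let $u_n(t)=\langle x/R\rangle^{-3/2}\Psi(n+t)$ for $0\le n<T$. By Theorem 12, $u_n-U(\cdot,0)\mathcal U^n\psi\to0$ uniformly in $n$. Hence $\mathfrak m(u_n)\ge c-o(1)$. By (18) and Theorem 12 again,
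$$(c-o(1))T\le\sum_n\mathfrak m(u_n)\le\langle\Psi,B_R\Psi\rangle\Big|_0^T+o(T)=o(T).$$
This is a contradiction. Thus $\mathcal H_0\subseteq\mathcal H_{\rm pp}(\mathcal U)$.

Now use induction on $N$. Apply the theorem to each cluster of a proper partition $a$. This shows that $\operatorname{Ran}W_a$ is contained in the sum of the spaces $\operatorname{Ran}(W_bP^b)$ with $b\le a$. So the spaces in the theorem span a dense subspace.

They are also mutually orthogonal. For two different partitions, some pair of particles lies in one cluster of the first, say, and in different clusters of the second. Its distance is bounded in probability under the first channel evolution, and tends to infinity in probability under the second. The sum is therefore closed and equals $\mathcal H$. ∎

**Remark 18.** The theorem covers the AC Stark Hamiltonian $\frac12p^2-\mathcal E(t)\cdot x+V(x)$, where $\mathcal E$ is continuous and periodic with mean zero. Choose a periodic curve $q$ with $\ddot q=\mathcal E$. The periodic translation by $q(t)$ and boost by $\dot q(t)$ transform this operator into $\frac12p^2+V(x+q(t))$, up to a scalar. The new pair potentials satisfy Assumption 1 whenever the original ones do.

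## 7 Discussion

The proof has a classical part and a quantum part. The classical part holds in every dimension. It shows that velocities change on few occasions, and that a system cannot expand at a substantial speed without an emission. The quantum part is the rotation average (10). A wave emitted from a small region has small angular momentum, so it cannot be aimed. Periodicity enters only in Section 6, where it identifies the slow states as bound states.

The problem is not settled here in every setting. On the line there are no rotations to average over, and emitted particles do meet others, so we make no claim for $d=1$. Local singularities are excluded because Corollary 3 and the force bounds in Lemma 1 use smoothness. Long-range potentials are excluded because they break the rotation symmetry of the comparison dynamics by a non-integrable amount. Coulomb systems with moving nuclei would require removing both of these last restrictions.
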